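\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\miss}{miss}

\title{Small regular subgraphs of every degree $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2022 Janzer, Sudakov and Tomon conjectured that for every $k\ge3$, an $n$-vertex graph of average degree $d$, where $C\log\log n\le d\le n^{1-2/k}$, has a $k$-regular subgraph on at most $nd^{-k/(k-2)}(\log n)^C$ vertices. We prove this conjecture for all $k$. The bound is optimal up to the polylogarithmic factor, even if the subgraph is only required to have average degree $k$.
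\end{abstract}

\section{Introduction}

A graph of average degree at least $2k$ has a subgraph of minimum degree at least $k$, as one sees by removing vertices of low degree one after another. This argument gives no bound on the order of the subgraph, and Erd\H os, Faudree, Rousseau and Schelp~\cite{EFRS90,EFRS91} asked how small it can be made. For graphs just above the threshold, they conjectured that a fixed proportion of the vertices can be discarded. Mousset, Noever and \v Skori\'c~\cite{MNS} discarded $\Omega(n/\log n)$ vertices, and Sauermann~\cite{Sau} proved the conjecture.

When the average degree $d$ is large, far smaller subgraphs exist. Random graphs show that one cannot go below $c_knd^{-k/(k-2)}$ vertices, even for subgraphs of \emph{average} degree $k$. Janzer, Sudakov and Tomon~\cite{JST} matched this bound for average degree up to a polylogarithmic factor, settling a conjecture of Feige and Wagner. They predicted that the subgraph can even be taken regular.

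\begin{conjecture}[Janzer, Sudakov, Tomon~\cite{JST}]\label{conj}
For every $k\ge3$ there is $C$ such that, for large $n$ and $C\log\log n\le d\le n^{1-2/k}$, every $n$-vertex graph of average degree at least $d$ has a $k$-regular subgraph on at most $nd^{-k/(k-2)}(\log n)^C$ vertices.
\end{conjecture}

At the lower end of the range this is the Erd\H os--Sauer problem, solved by Janzer and Sudakov~\cite{JS}; the term $\log\log n$ is necessary~\cite{PRS}. Just beyond the upper end, at $d=n^{1-2/k+\eps}$, Janzer~\cite{J1,J2} found $k$-regular subgraphs of bounded order for even $k$ and for $k=3$. In between, the strongest result in the literature concerns minimum degree and even $k$.

\begin{theorem}[Hunter, B.~Janzer, O.~Janzer, Sudakov~\cite{HJJS}]\label{thm:hjjs}
For even $k\ge4$, every $n$-vertex graph of minimum degree at least $d\ge k$ has a subgraph of minimum degree at least $k$ on $O_k(\max\{nd^{-k/(k-2)}(\log n)^{180},\log n\})$ vertices.
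\end{theorem}

We prove Conjecture~\ref{conj} in full.

\begin{theorem}\label{thm:main}
For every $k\ge3$ there is $C$ such that, for large $n$, every $n$-vertex graph of average degree at least $d\ge C\log\log n$ has a $k$-regular subgraph on at most
\[ \max\{1,\;nd^{-k/(k-2)}\}\,(\log n)^C \]
vertices.
\end{theorem}

In particular, the question of Erd\H os, Faudree, Rousseau and Schelp is answered up to a polylogarithmic factor for odd $k$ too. Our exponent $C$ is large, and we do not optimize it.

Logarithms are binary, implicit constants depend only on $k$, and roundings are omitted. In a graph of maximum degree at most $k$, a vertex $v$ is \emph{deficient} if $0<\deg v<k$. Its \emph{deficiency} is then $k-\deg v$, and all other vertices have deficiency $0$. The \emph{correlation} of random variables $X,Z$ is the $L^2$ norm of the operator $f\mapsto\E[f(X)\mid Z]$ on functions of mean zero. Distances between laws are total variation distances. We write $\Pr[X\mid Z]$ for the conditional probability of the value that $X$ actually takes. If $Q\ge0$ and $\sum Q\le1$, then each of the inequalities
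\begin{equation}\label{eq:point}
\Pr[X]\ge\gamma Q(X),\qquad \Pr[X\mid Z]\le\gamma^{-1}\Pr[X\mid Z,Z']
\end{equation}
fails with probability at most $\gamma$. We also use Cheeger's inequality~\cite{SJ}, that a reversible chain of conductance $\Phi$ has second eigenvalue at most $1-\Phi^2/2$, and Marton's inequality~\cite{Mar}, that in a product of $b$ probability spaces the expected Hamming distance to a set of measure $e^{-D}$ is at most $\sqrt{bD/2}$.

\section{Proof of Theorem~\ref{thm:main}}

We rely on the following result, whose first bound is due to~\cite{JS} when $q$ is fixed.

\begin{lemma}[Chakraborti, Janzer, Methuku, Montgomery~\cite{CJMM}]\label{lem:reg}
There is $C_0$ such that for $3\le q\le n/2$, every $n$-vertex graph of average degree at least $C_0\min\{q^2\log\log n,\;q\log n\}$ has a $q$-regular subgraph.
\end{lemma}

Let $G$ have $n_0$ vertices and average degree at least $d_0\ge C\log\log n_0$. By lowering $d_0$ we may assume that $m_0:=n_0d_0^{-k/(k-2)}\ge1$. Put $L=\log n_0$ and $M=m_0L^C$. Suppose for a contradiction that $G$ has no $k$-regular subgraph on at most $M$ vertices. Then $M<n_0$ by Lemma~\ref{lem:reg}.

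Let $n\ge M$ be minimal such that some $n$-vertex subgraph of $G$ has average degree at least $d:=(n/m_0)^{1-2/k}$. Then $d\ge L^{C/3}$ and $dm_0\le n\le d^3m_0$. Applying Lemma~\ref{lem:reg} to a maximum cut of this subgraph gives a bipartite $\lceil d/L^2\rceil$-regular graph $\Gamma_0$, with sides $V^+$ and $V^-$. By Lemma~\ref{lem:reg} and the minimality of $n$,
\begin{equation}\label{eq:sparse}
\text{any $x$ vertices of $\Gamma_0$ span average degree at most }
\begin{cases}L^2&\text{if }x\le M,\\ d(x/n)^{1/3}&\text{if }x>M.\end{cases}
\end{equation}
Write $a\lesssim b$ for $a\le L^{O(1)}b$. By \eqref{eq:sparse}, a subgraph of $\Gamma_0$ of average degree $\gtrsim d$ has $\gtrsim n$ vertices. We use parameters
\[ L\ll t\ll J\ll B\ll 1/p\ll 1/\eps\ll\kappa\ll K\ll L^C, \]
each a power of $L$ whose exponent is large in terms of $k$ and the preceding exponents. Set
\[ m=Km_0,\quad m_1=pn,\quad \lambda=L^2/t,\quad \eta=J^{-3},\quad r=\lfloor k/2\rfloor,\quad \sigma=d^{1/(k-2)}. \]
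Note that $m_0=n/(d\sigma^2)$.

For a subgraph $\Gamma$ of $\Gamma_0$, let $T=\hom(K_{r,r},\Gamma)$. Starting from $\Gamma_0$, delete all edges that lie in more than $L^2T/e(\Gamma_0)$ of these homomorphisms, and repeat for as long as the deletion at least halves $T$. There are $O(L)$ rounds, each removing at most $r^2e(\Gamma_0)/L^2$ edges. We obtain a graph $\Gamma$ with $e(\Gamma)\gtrsim nd$ in which
\begin{equation}\label{eq:even}
\text{every edge lies in $\lesssim T/(nd)$ homomorphisms of $K_{r,r}$.}
\end{equation}
We say that we are in the \emph{clustered case} if $k$ is odd and $T>\kappa nd^r\sigma^{r-1}$. Let $F=K_{r,r}$ in the clustered case and $F=K_2$ otherwise.

\begin{claim}\label{claim:host}
There is $V\subseteq V(\Gamma)$ with $\hom(F,\Gamma[V])\gtrsim\hom(F,\Gamma)$ and the following property. Let $\mu$ be the law of the image of an edge under a uniformly random homomorphism $F\to\Gamma[V]$, and let $\pi$ denote its marginal on either side. Then $\mu(uv)\lesssim1/(nd)$ and $1/n\lesssim\pi(v)\lesssim1/n$ for all $u,v\in V$, and the two ends of a $\mu$-random edge have correlation at most $1-\lambda$.
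\end{claim}

\begin{proof}
Choose $V$ to maximize $H/|V|^{1+1/L}$, where $H=\hom(F,\Gamma[V])$. Then $H/|V|\ge\hom(F,\Gamma)/(2n)$. Each edge lies in $\lesssim\hom(F,\Gamma)/(nd)$ homomorphisms, so $\Gamma[V]$ has average degree $\gtrsim d$. Hence $|V|\gtrsim n$ and $H\gtrsim\hom(F,\Gamma)$, which gives the upper bounds on $\mu$ and $\pi$. By maximality every vertex lies in at least $H/|V|$ homomorphisms, so $\pi(v)\gtrsim1/n$.

If $S\subseteq V$ and $x=|S|/|V|\le1/2$, then a proportion of at least $1-x^{1+1/L}-(1-x)^{1+1/L}\gtrsim x$ of the homomorphisms meet both $S$ and $V\setminus S$. Thus the random walk defined by $\mu$ has conductance $\gtrsim1$. Its second eigenvalue is the correlation in question.
\end{proof}

From now on all random vertices lie in $V$. In the clustered case we replace $\Gamma$ by $\Gamma[V]$, which preserves \eqref{eq:even}. Write $\psi(u,v)=\mu(uv)/(\pi(u)\pi(v))$, so that $\psi\lesssim n/d$.

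We pause to describe the strategy. The proof of Theorem~\ref{thm:hjjs} finds many subgraphs with few vertices of low degree, fixes these vertices by the pigeonhole principle, and takes the union of a sunflower. The kernel of the sunflower may have large degrees, so the result is not regular. We also fix the deficient vertices by pigeonhole, but we repair them by switching along alternating paths, in the spirit of the absorbing method~\cite{RRS}. For this, our nearly regular graphs must contain the edges that the switches remove. The main claim says that we can prescribe many more edges than there are deficient vertices, and so this freedom survives the pigeonhole step.

\begin{claim}\label{claim:main}
There is a random tuple of $O(1)$ vertices, called a \emph{terminal}, whose entries have law $\pi$ and whose first two entries form an edge of law $\mu$, such that the following holds. Let $Y$ be a list of $Bm$ independent terminals. Independently, let $W$ consist of $2B^2m_1$ independent samples from $\pi$ on each side. Then $(Y,W)$ can be coupled with a graph $P\subseteq\Gamma$ such that
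\begin{enumerate}[(i)]
\item $P$ has maximum degree at most $k$ and at most $B^2m$ vertices, all occurring in $W$ or $Y$;
\item the number of deficient vertices of $P$, plus the number of terminals in $Y$ whose edge is not in $P$, has expectation $O(tm)$.
\end{enumerate}
\end{claim}

The proof of this claim occupies Sections~\ref{sec:count}--\ref{sec:clustered}. Both it and the deduction of the theorem use the next lemma, which says that a rapidly mixing chain still mixes in a random environment.

\begin{lemma}\label{lem:mix}
Let $\pi_0,\dots,\pi_t$ be finite probability spaces. Let $P_j\colon L^2(\pi_{j-1})\to L^2(\pi_j)$ be nonnegative operators that preserve constants and means and have norm at most $1-\lambda$ on functions of mean zero. Let a function $0\le f_0\le n_0^{O(1)}$ and nonnegative operators $Q_j',Q_j''$ be independent and random, with $\E f_0\equiv1$ and $\E Q_j'=\E Q_j''=P_j$. Put $f_j=\frac12(Q_j'+Q_j'')f_{j-1}$ and
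\[ \delta=\frac1{n_0}+\sum_{j=1}^t\E\big(\|Q_j'1-1\|_1+\|Q_j''1-1\|_1\big)+\sum_{j=0}^t\E|\pi_j(f_j)-1|. \]
Then $\E\|f_t-1\|_1=O(\sqrt\delta)$.
\end{lemma}

\begin{proof}
We may assume $\delta\le1$. Let $g_0=f_0/\max\{1,\pi_0(f_0)\}$. Given $g=g_{j-1}$, put $h'=Q_j'g/\max\{1,Q_j'1\}$, define $h''$ likewise, and let $h=(h'+h'')/2$ and $g_j=h/\max\{1,\pi_j(h)\}$. Then $g_j\le h\le f_j$, so $\E g_j\le1$ pointwise. Since $g$ is independent of $Q_j'$, we have $\E\pi_j(Q_j'g-h')\le\E\|Q_j'1-1\|_1$. Also $\pi_j(h-g_j)\le|\pi_j(f_j)-1|$. Summing these losses gives $\E\pi_t(g_t)\ge1-\delta$, and hence $\E\|f_t-g_t\|_1\le\delta$.

By Cauchy--Schwarz, $h'^2\le Q_j'(g^2)$. Using the independence of $Q_j'$ and $Q_j''$, and $\pi_{j-1}(g)\le1$, we get
\[ \E\big[\|g_j\|_2^2\mid g\big]\le\tfrac12\|g\|_2^2+\tfrac12\|P_jg\|_2^2\le(1-\lambda/2)\|g\|_2^2+\lambda/2. \]
As $\lambda t=L^2$, it follows that $\E\|g_t\|_2^2\le1+1/n_0$. Therefore $\E\|g_t-1\|_2^2\le3\delta$.
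\end{proof}

We now deduce the theorem from Claim~\ref{claim:main}. Let $h=\lceil5\log L\rceil+8$.

\begin{definition}[Gadget]
A \emph{gadget} consists of two trees of depth $h$, with roots on opposite sides, and some paths. Each root has one child, and every other vertex of depth less than $h$ has $k-1$ children. The leaves of the two trees are paired, and each pair is joined by $k-1$ paths of length $4t+3$. The $2t+1$ edges in even places on such a path are called \emph{switches}.
\end{definition}

Removing the switches from a graph and adding the other edges of the gadget raises the degree of each root by $1$ and that of each other tree vertex by $k$. No other degree changes. We shall insert gadgets in $L+1$ rounds. A \emph{position} is a round together with a switch or a non-root tree vertex of the abstract gadget. There are fewer than $J$ positions.

For each switch position $f$, independently, take a list $E_f$ of $m_1$ independent terminals and a set $W_f$ as in Claim~\ref{claim:main}. Let $U_f$ be the set of vertices occurring in $E_f$ or $W_f$. Colour the vertices outside $\bigcup_fU_f$ at random with $J$ colours. Give each tree position its own colour, and call one further colour \emph{spare}. By Chernoff's inequality, the following hold with probability at least $1-1/n_0$ for all $x\in V$ and all $f$.
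\begin{enumerate}[(P1)]
\item Over the edges in either half of $E_f$, the average of $\psi(x,v)$, where $v$ is the end on the side opposite to $x$, is $1\pm d^{-1/3}$.
\item The vertex $x$ occurs at most $L^2$ times in $E_f$.
\item Every colour class has measure at least $1/(2J)$ under $\mu(\,\cdot\mid x)$.
\end{enumerate}

Consider a gadget path, and let $E_1,\dots,E_{2t+1}$ be the lists of its switches, read from one end. The \emph{walk} from a vertex $x$ at that end chooses an entry $vu$ of $E_1$ with probability proportional to $\psi(x,v)$. It continues in the same way from $u$, until it has chosen an entry of the middle list $E_{t+1}$. By (P1) and induction,
\begin{equation}\label{eq:walk}
\text{if $x$ has law $\pi$, then each entry is chosen with probability at most $2/m_1$.}
\end{equation}
Let $\Delta(x)$ be the distance between the law of the last entry and the uniform law, or $0$ if (P1) fails. Apply Lemma~\ref{lem:mix} with $f_0=\psi(x,\cdot)$ for a $\pi$-random $x$, where $Q_j'f(w)$ and $Q_j''f(w)$ are the averages of $f(v)\psi(u,w)$ over the two halves of $E_j$. By (P1) we have $\delta=O(t^2d^{-1/3})$, and the walk ends at the entry $vu$ with probability $(1+O(td^{-1/3}))f_t(v)/m_1$. Hence $\E\,\pi(\Delta)\le d^{-1/7}$.

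For a family $\mathcal F$ of graphs and a multiset $Y$ of entries of a list, let $\miss(Y)$ be the minimum, over $P\in\mathcal F$, of the number of entries of $Y$ whose edge is not in $P$.

\begin{claim}\label{claim:abs}
We can fix the lists, sets and colours so that (P1)--(P3) hold, $\pi(\Delta)\le d^{-1/8}$ for both ends of every path, and for every $f$ there is a nonempty family $\mathcal F_f$ of subgraphs of $\Gamma$ as follows.
\begin{enumerate}[(i)]
\item Its members all have the same deficiency function. Each has at least one edge, maximum degree at most $k$, and at most $B^2m$ vertices, of which at most $J^2m$ are deficient. These vertices lie in $U_f$ and in no other $U_{f'}$.
\item There is a set of at most $B^{-1/4}m_1$ \emph{bad} entries of $E_f$ such that every Poisson process $Y$ on the other entries, with intensity at most $Bm/(2m_1)$ at each, satisfies $\E\miss(Y)\le\eta\,\E|Y|$.
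\end{enumerate}
\end{claim}

\begin{proof}
Let $Y$ consist of $Bm$ independent uniformly random entries of $E_f$. In expectation at most $m$ of them are repeats. Replacing these by fresh terminals gives $Bm$ independent terminals, so Claim~\ref{claim:main} supplies a graph $P$. Delete from $P$ the vertices outside $U_f$ and those in any other $U_{f'}$. A given vertex lies in $U_{f'}$ with probability $\lesssim B^2p$, so we delete $O(m)$ vertices in expectation. The number of deficient vertices and missed entries thus still has expectation $O(tm)$.

By Markov's inequality we can fix the lists, sets and colours so that the first two assertions hold and, for each $f$, this number is at most $J^2m$ with probability at least $1/2$. There are at most $(kn+1)^{J^2m}$ possible deficiency functions, so one of them occurs together with this event with probability at least $2^{-3LJ^2m}$. Let $\mathcal F_f$ consist of the graphs arising in this way. Then (i) holds, and Marton's inequality gives
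\[ \E\miss(Y)\le J^2m+\sqrt{3LJ^2B}\,m. \]

For an intensity function $\rho$ on $E_f$, of total mass $|\rho|$, let $g(\rho)$ be the expectation of $\miss$ on the corresponding Poisson process. Let $\rho_0\equiv Bm/m_1$. Making the number of entries Poisson costs at most $\sqrt{Bm}$, so $g(\rho_0)\le B^{2/3}m$. Moreover $g(\rho+\rho')\ge g(\rho)+g(\rho')$. Choose $\rho^*\le\rho_0$ of maximum mass subject to $g(\rho^*)\ge\eta|\rho^*|$, and call an entry bad if $\rho^*>\rho_0/2$ there. Since $|\rho^*|\le B^{2/3}m/\eta$, at most $B^{-1/4}m_1$ entries are bad. An intensity violating (ii) could be added to $\rho^*$, contradicting maximality.
\end{proof}

Let $S$ be the set of vertices $x$ such that, for some end of some path, either $\Delta(x)>\eta$ or the walk from $x$ uses a bad entry with probability more than $\eta$. By \eqref{eq:walk} and Markov's inequality, $|S|\le B^{-1/5}n$.

The trees serve to avoid $S$ and to spread out the starting points of the walks. We grow them by drawing each child of a vertex $x$ from $\mu(\,\cdot\mid x)$, conditioned on the colour of its position. By (P3), each value has probability at most $J^2/d$. For $X\subseteq V$, let $\partial X$ be the set of vertices with at least $J^{-5}d$ neighbours in $X$. By induction on $j$, if the root is outside $\partial^jX$, then a given vertex of depth $j$ lands in $X$ with probability at most $j\eta$.

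\begin{claim}\label{claim:shrink}
If $|X|\le B^{-1/5}n$, then $|\partial X|\le\max\{d^{-1/2},(|X|/n)^{1/6}\}\,|X|$ and $|\partial^hX|\le d^{-4}|X|$.
\end{claim}

\begin{proof}
Take $X'\subseteq\partial X$ of size $\min\{|X|,|\partial X|\}$. The set $X\cup X'$ spans at least $J^{-5}d|X'|/2$ edges, so \eqref{eq:sparse} gives $|X'|\le4J^5\max\{L^2/d,(|X|/n)^{1/3}\}|X|$. The first bound follows. In $h$ iterations, either the size shrinks eight times by a factor $d^{-1/2}$, or the density is raised to the power $7/6$ at least $5\log L$ times, which leaves the empty set.
\end{proof}

Our graph will contain one member of each $\mathcal F_f$. These members are vertex-disjoint, and their deficiencies do not depend on the choice. We first move the deficiencies out of $S^*=\partial^hS$, which has at most $m_0$ vertices.

Every vertex has at least $d/J^2$ spare neighbours. By \eqref{eq:sparse}, every $X\subseteq S^*$ therefore has at least $k|X|$ spare neighbours. So Hall's theorem gives each vertex of $S^*$ its own $k$ spare neighbours. While some vertex of $S^*$ is deficient, join it to as many of its own neighbours as it needs. A spare vertex can be reached only from its owner, so this adds a forest with at most $km_0$ new vertices.

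The total deficiencies of the two sides are congruent modulo $k$. We make them equal by assigning deficiency $k$ to some unused spare vertices outside $S^*$. Pairing units of deficiency across the sides gives at most $J^4m$ \emph{demands}. Each is a pair of vertices outside $S^*$, and no vertex is in more than $k$ of them.

\begin{claim}\label{claim:round}
Suppose that $z$ demands remain at the start of a round. Then we can choose members of the families of this round, and gadgets rooted at $z/2$ or more of the demands, so that the gadgets are disjoint apart from their roots, the tree vertices have the colours of their positions, and each switch lies in the member chosen for its position.
\end{claim}

\begin{proof}
Each demand proposes a Poisson number of independent gadgets, with mean $1$. In a proposal the trees are grown as above. On each path we run the walks from its two ends $x,x'$, coupled so that they choose the same middle entry except with probability at most $\Delta(x)+\Delta(x')$. The \emph{load} of a vertex at a tree position is the expected number of proposals that put it there. The loads at each position sum to $z$. We discard a proposal in each of the following events.
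\begin{enumerate}
\item A leaf lies in $S$, a walk uses a bad entry, or two walks fail to meet. This has probability $O(Jh\eta)$.
\item A leaf $v$ has load more than $Bm\pi(v)/4$. For a given position, the set $X$ of such $v$ has size $\lesssim nz/(Bm)$, so $|X|\le\min\{B^{-1/5}n,d^3z\}$. By Claim~\ref{claim:shrink}, at most $kz/d$ demands have a root in $\partial^hX$. For the others, this leaf lands in $X$ with probability at most $h\eta$.
\item A tree vertex has load more than $\eta$. Now $|X|\le z/\eta\le n/\sqrt d$, so $|\partial^jX|\le d^{-1/12}z/\eta$ for all $j\ge1$, and the same argument applies.
\end{enumerate}
The surviving proposals form a Poisson process, and so do the entries they use in any one list. By \eqref{eq:walk}, the latter process satisfies the hypothesis of Claim~\ref{claim:abs}(ii). Choose a member of $\mathcal F_f$ attaining $\miss$, and discard the proposals whose switch it misses. In expectation there are at most $\eta z$ of these for each $f$.

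Finally, discard proposals that meet another surviving proposal at the same position. For each position, the probability of this is at most $\eta$, by the third event for tree positions and by (P2) for switches. Different positions cannot clash, because the colour classes and the chosen members are all disjoint.

Altogether we discard $O(Jh\eta z)\le z/10$ proposals in expectation, while $(1-1/e)z$ demands make a proposal in expectation. So in some outcome at least $z/2$ demands keep one.
\end{proof}

After $L+1$ rounds no demand remains. The chosen members, the forest and the gadgets, with the switches removed, form a graph with at least one edge in which every degree is $0$ or $k$. It has at most $JB^2m+O(J^5m)\le M$ vertices. This contradiction proves the theorem, subject to Claim~\ref{claim:main}.

\subsection{Proof of Claim~\ref{claim:main}: counting}\label{sec:count}

We first show that certain homomorphism counts cannot be large, since $\Gamma$ would otherwise have a $k$-regular subgraph of polylogarithmic order. The method combines Janzer's counting of closed walks~\cite{J1} with an expander argument like those of Sudakov and Tomon~\cite{ST} and Tomon~\cite{Tom}. A case distinction based on homomorphism counts is also used for odd $k$ in~\cite{HJJS}.

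Let $\PP$ be a probability measure on a set $\Omega$, with all atoms at least $n_0^{-O(1)}$. Fix $s=O(1)$ partitions of $\Omega$, and call their parts \emph{lines}. For $\Omega'\subseteq\Omega$, the $i$th \emph{step} in $\Omega'$ resamples a point from $\PP$ conditioned on $\Omega'$ and on its line in the $i$th partition. A \emph{sweep} consists of steps $1,\dots,s$.

\begin{lemma}\label{lem:exp}
Every nonempty $\Omega_0\subseteq\Omega$ has a nonempty subset $\Omega'$ such that $\PP(\Omega'\mid\ell)=\Omega(\PP(\Omega_0))$ for every line $\ell$ meeting $\Omega'$, and the states before and after a stationary sweep in $\Omega'$ have correlation at most $1-L^{-3}$.
\end{lemma}

\begin{proof}
Let $\theta=1/L$, and let $g(X)$ be the sum of $\PP(\ell)$ over the lines meeting $X$. Choose $\Omega'\subseteq\Omega_0$ to minimize $g(\Omega')/\PP(\Omega')^{1-\theta}$. Then
\[ \PP(\Omega')/g(\Omega')\ge\PP(\Omega')^\theta\,\PP(\Omega_0)/s=\Omega(\PP(\Omega_0)). \]
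Comparing $\Omega'$ with $\Omega'\setminus\ell$ gives $\PP(\ell\mid\Omega')\ge\PP(\ell)/g(\Omega')$. This proves the first assertion.

Now work with $\PP$ conditioned on $\Omega'$, and let $X\subseteq\Omega'$ have measure $x\le1/2$. On each line, mark the points of $X$ or those of $\Omega'\setminus X$, whichever weigh less. Let $y$ be the measure of the marked points. The unmarked parts of $X$ and $\Omega'\setminus X$ meet no common line. So if $y\le x$, minimality gives $(x-y)^{1-\theta}+(1-x-y)^{1-\theta}\le1$. In any case $y\ge\theta x/4$. Hence the chain that performs a uniformly random step has conductance $\Omega(\theta)$.

Let $A_i$ be the orthogonal projection corresponding to step $i$. By Cheeger's inequality, $\sum_i\|f-A_if\|^2=\Omega(\theta^2)\|f\|^2$ whenever $f$ has mean zero. Put $f_0=f$ and $f_i=A_if_{i-1}$. Then
\[ \|f-A_if\|^2\le\|f-f_i\|^2\le s\sum_j\|f_{j-1}-f_j\|^2=s(\|f\|^2-\|f_s\|^2), \]
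and the second assertion follows.
\end{proof}

A \emph{schedule} on a graph is a cyclic sequence of vertices and edges covering its vertex set. To run it, we repeatedly replace the vertices of the next item by new vertices with the same roles. It is a \emph{$k$-schedule} if each vertex meets exactly $k$ neighbours during its lifetime. We need two examples.
\begin{enumerate}[(S1)]
\item On $K_{r,k-r}$, replace single vertices, alternating between the sides and treating each side cyclically. A vertex on the side of size $a$ starts with $k-a$ neighbours and meets $a$ more.
\item For $k=2r+1$, on an $(r+1)$-regular graph, replace the edges of a perfect matching cyclically. A vertex starts with $r+1$ neighbours and meets $r$ more.
\end{enumerate}

\begin{lemma}\label{lem:close}
Let $\omega$ be a random homomorphism from a graph $H$ of order $O(1)$ to $\Gamma$, with atoms at least $n_0^{-O(1)}$. Suppose that $S_1,\dots,S_s\subseteq V(H)$, where $s=O(1)$, restrict to a $k$-schedule on a subgraph $H'$. Then the event that
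\[ \Pr\big[\omega(v)\mid\omega|_{V(H)\setminus S_i}\big]\le L^{-20}\quad\text{for all $i$ and all }v\in S_i\cap V(H') \]
has probability less than $1/2$.
\end{lemma}

\begin{proof}
Otherwise apply Lemma~\ref{lem:exp} to this event, with step $i$ resampling $S_i$. In every step, a replaced vertex of $H'$ takes any given value with probability $O(L^{-20})$. After $L^5$ sweeps, all transition probabilities are within a factor $2$ of the stationary ones.

Choose a closed sequence of $3L^5$ sweeps with probability proportional to the product of its transition probabilities. The total weight is at least $1/2$. Hence, on any stretch that omits $L^5$ consecutive sweeps, its law is at most $4$ times that of the stationary chain. Any two steps lie on such a stretch, so the expected number of coincidences among the new vertices of $H'$ is $O(L^{10}L^{-20})$. Two vertices created in the same step are adjacent, and so distinct. For a sequence with no coincidence, the union of the images of $H'$ is $k$-regular and has $O(L^5)\le M$ vertices, a contradiction.
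\end{proof}

For a tuple $\bx$ of vertices, let $N(\bx)$ be its common neighbourhood in $\Gamma$, and let $c(\bx)=|N(\bx)|$. Put $T_j=\hom(K_{j,r},\Gamma)=\sum_{\bx}c(\bx)^j$, the sum being over $r$-tuples. Then $T_r=T$ and $T_1\le nd^r$. By log-convexity,
\begin{equation}\label{eq:convex}
T/T_{r-1}\ge(T/T_1)^{1/(r-1)}\qquad(r\ge2).
\end{equation}
Call an $(r+1)$-tuple \emph{heavy} if it has at least $L^{20}$ common neighbours. A \emph{bridge} for tuples $\bx,\by$ is an ordered edge $uv$ with $u\in N(\bx)$ and $v\in N(\by)$. Let $e(\bx,\by)$ be the number of bridges, and let $Z=\sum e(\bx,\by)^r$, the sum being over pairs of $r$-tuples. For odd $k$, recall that $d=\sigma^{2r-1}$.

\begin{lemma}\label{lem:count}
\begin{enumerate}[(i)]
\item If $k$ is even, then $T\lesssim nd^r$.
\item If $k$ is odd, then $\sum_{\bz\text{ heavy}}c(\bz)^r\lesssim T$.
\item If $k$ is odd, then $Z\lesssim R^2\sigma/n$, where $R=\max\{T,nd^r\sigma^{r-1}\}$.
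\item If $k=3$ and $\gamma\ge1$, then the values $e(x,y)$ that are at least $2\gamma$ sum to $\lesssim nd^3/\gamma+nd^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a uniformly random homomorphism of $K_{r,r}$. By Lemma~\ref{lem:close} with (S1), we have $T<L^{21}T_{r-1}$. Now use \eqref{eq:convex}.

(ii) The sum counts homomorphisms of $K_{r,r+1}$ whose larger side is heavy. Choose one uniformly. Given the rest, a vertex of the smaller side is uniform on at least $L^{20}$ values. Deleting a vertex of the larger side leaves one of at most $T$ homomorphisms. So Lemma~\ref{lem:close} with (S1) shows that the sum is less than $L^{21}T$.

(iii) A \emph{frame} consists of $r$-tuples $\bx,\by$ and bridges $u_0v_0,\dots,u_rv_r$ for them. It is a homomorphic image of an $(r+1)$-regular graph with perfect matching $u_0v_0$, $x_iu_i$, $y_iv_i$ $(1\le i\le r)$. Write $\bu=(u_0,\dots,u_r)$ and $\bv=(v_0,\dots,v_r)$. We first show that
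\begin{equation}\label{eq:frames}
\text{fewer than $L^{41}Z$ frames have $\bu$ heavy and no $(\by,u_i)$ heavy.}
\end{equation}
Otherwise choose such a frame uniformly. Given the rest, $x_i$ is uniform on $N(\bu)$. Deleting a bridge leaves one of at most $Z$ configurations, so with probability $1-o(1)$ each bridge has at least $L^{40}$ alternatives. Fewer than $L^{20}$ of these share the same $u_i$. This contradicts Lemma~\ref{lem:close}, applied with (S1) on $(\bx,\bu)$ and with $v_i$ resampled together with $u_i$.

Call a bridge $uv$ \emph{light} if neither $(\bx,v)$ nor $(\by,u)$ is heavy, and let $e'(\bx,\by)$ count the light bridges. By H\"older's inequality, the $r$th power of the number of bridges with $(\bx,v)$ heavy is at most $c(\by)^{r-1}\sum c(\bx,v)^r$, where the sum is over $v\in N(\by)$ with $(\bx,v)$ heavy. For fixed $v$, we have $\sum_{\by\in N(v)^r}c(\by)^{r-1}\lesssim T/n$ by \eqref{eq:even}. So (ii) and symmetry give
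\begin{equation}\label{eq:heavy}
\sum(e-e')^r\lesssim T^2/n.
\end{equation}

Let $\gamma\ge1$. Call $(\bx,\by)$ \emph{rich} if $e'\ge\gamma\max\{1,c(\bx)/\sigma,c(\by)/\sigma\}$. Put $Z'=\sum_{\text{rich}}e'^{\,r}$ and $\bar Z=\max\{Z,R^2\sigma/n\}$. We claim that
\begin{equation}\label{eq:rich}
Z'\lesssim\bar Z/\gamma.
\end{equation}
Suppose that $\gamma Z'\ge L^a\bar Z$ for a large constant $a$; in particular $\gamma\ge L^a$. Choose a rich pair with probability $e'^{\,r}/Z'$, and then $r+1$ independent uniformly random light bridges. Each resulting frame has probability $1/(Z'e')\le L^{-a}/\bar Z$. By \eqref{eq:frames} and symmetry, with probability $1-o(1)$ neither $\bu$ nor $\bv$ is heavy. In that event, every vertex of the frame has fewer than $L^{20}$ possible values given all the others. To contradict Lemma~\ref{lem:close} with (S2), it now suffices to show that, with probability $1-o(1)$, every value of each matching edge has conditional probability at most $L^{1-a}$ given the rest.

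This is clear for $u_0v_0$. Deleting $x_1$ and $u_1$ leaves an $(r-1)$-tuple $\bx^-$, the tuple $\by$, $r$ bridges for them, and a vertex $v_1\in N(\by)$. Let $Z^-=\sum e(\bx^-,\by)^r$. Summing first over the bridges and using H\"older's inequality gives
\[ Z^-\le Z^{1-1/r}(Td^r)^{1/r}\le\bar Z/\sigma, \]
because $Td^r\sigma^r\le R^2\sigma/n$. By \eqref{eq:point} with $Q=1/(Z^-c(\by))$, with probability at least $1-1/L$ the remaining configuration has probability at least $\sigma/(L\bar Zc(\by))$. Every frame extending it has probability at most $\sigma/(\gamma Z'c(\by))$, and the ratio is at most $L^{1-a}$. The other matching edges are symmetric, so \eqref{eq:rich} holds.

The pairs that are not rich contribute to $\sum e'^{\,r}$ at most
\[ \gamma^{r-1}\sum e(\bx,\by)\Big(1+\frac{c(\bx)^{r-1}+c(\by)^{r-1}}{\sigma^{r-1}}\Big)\le\gamma^{r-1}\big(nd^k+2Td^r\sigma^r\big)\le3\gamma^{r-1}R^2\sigma/n. \]
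Take $\gamma$ to be a large fixed power of $L$. Together with \eqref{eq:heavy} and \eqref{eq:rich}, this gives $Z\le\bar Z/2+L^{O(1)}R^2\sigma/n$, which proves (iii).

(iv) Here $\bar Z=nd^3$ and $T\le nd$, and a pair is rich exactly when $e'\ge\gamma$. So the assertion follows from \eqref{eq:heavy} and \eqref{eq:rich}.
\end{proof}

\subsection{Proof of Claim~\ref{claim:main}: coupling}\label{sec:couple}

The graph $P$ will arise from a small pattern by replacing vertices with $m$-sets and edges with nearly perfect matchings, like the matching blow-ups of~\cite{HJJS}. We build it from the following phenomenon. Write $m$ independent copies of a random tuple as the rows of a table, and then forget the order within each column. Under suitable conditions the columns look almost independent, so the table can be assembled from independent samples and also taken apart into them.

In what follows, \emph{typically} means with probability $1-O(\eps)$.

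\begin{definition}[Free and loose]
Let $y=(y_i)$ be a random tuple. Each coordinate has a \emph{reference law} $\nu_i$, which is its own law unless stated otherwise. Each coordinate is declared \emph{short} or \emph{long}, and long coordinates are vertices with reference law $\pi$. Put $\ell_i=\eps m$ for short and $\ell_i=m_1$ for long coordinates.

A \emph{blank} consists of lists of $\ell_i$ samples from $\nu_i$, one list for each $i$, with all samples independent. The \emph{disguise} $[y]$ is obtained from a blank by writing each $y_i$ over an independent uniformly random entry of its list. A random variable $x$ is \emph{$\delta$-free} of $y$ if $(x,[y])$ is within distance $\delta$ of a sample from the reference law of $x$ together with an independent blank. The tuple $y$ is \emph{$\delta$-loose} if, in some order, each coordinate is $\delta$-free of the tuple of later ones.
\end{definition}

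\begin{lemma}\label{lem:free}
Let $y$ have $O(1)$ coordinates, and suppose that typically
\begin{enumerate}[(F1)]
\item $\Pr[y_S\mid x]\le\prod_{i\in S}\sqrt K\,m_0\nu_i(y_i)$ for every nonempty set $S$ of short coordinates, and
\item $\Pr[y_i\mid x]\le\eps^5$ for every long coordinate $i$.
\end{enumerate}
Then $x$ is $O(\eps)$-free of $y$. The same holds for lists of half the length.
\end{lemma}

\begin{proof}
Fix $x$, and let $\phi_S=\Pr[y_S\mid x]/\prod_{i\in S}\nu_i(y_i)$. Call a value of $y$ good if it satisfies (F1) and (F2). Since $m_1\pi(v)\gtrsim p$, a good value has $\phi_S\le\eps^2\prod_{i\in S}\ell_i$ for every nonempty $S$: use (F1) if $S$ has a short coordinate, and (F2) otherwise.

The density of $[y]$ with respect to a blank is the average of the full ratio $\phi$ over all ways to select one entry from each list. Let $D$ be the part of this average that comes from good values, so that $\E D=\Pr[y\text{ good}\mid x]$ for a blank. Two selections that agree in exactly the lists $S\ne\emptyset$ contribute at most $\eps^2\prod_{i\in S}\ell_i$ in expectation. Such pairs form a proportion of at most $\prod_{i\in S}1/\ell_i$. Thus $D$ has variance $O(\eps^2)$, and averaging over $x$ gives the result.
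\end{proof}

\begin{lemma}\label{lem:chain}
Let $x,\xi_0,(\xi_1,y_1),\dots,(\xi_t,y_t)$ be such that $(\xi_j,y_j)$ depends on the earlier variables only through $\xi_{j-1}$. Suppose that $\xi_0$ has atoms at least $n_0^{-O(1)}$ and that $\xi_{j-1},\xi_j$ have correlation at most $1-\lambda$. Suppose also that, for lists of half the length, both $\xi_j$ and $(x,y_1,\dots,y_{j-1})$ are $\delta$-free of the tuple $y_j$, where $\delta\ge1/n_0$. Then
\begin{enumerate}[(i)]
\item $(x,y_1,\dots,y_j)$ is $t\delta$-free of $(y_{j+1},\dots,y_t)$ for each $j\ge0$;
\item $(x,\xi_t,[y_1],\dots,[y_t])$ is within distance $O(t\sqrt\delta)$ of independent copies of $x$ and $\xi_t$ together with independent blanks.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(O_j',O_j'')$ be a half-length disguise of $y_j$ and a half-length blank, in random order. Merging and shuffling their lists produces $[y_j]$, so we may work with these pairs. Part (i) follows by replacing the pairs by blanks, starting from the last.

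For (ii), let $D_j(O\mid a,b)$ be the density of the half-length disguise of $y_j$, given $\xi_{j-1}=a$ and $\xi_j=b$, with respect to a blank. Now let $x$ and all $O_j',O_j''$ be independent, the latter being blanks. Put
\[ f_0(a)=\frac{\Pr[\xi_0=a\mid x]}{\Pr[\xi_0=a]},\qquad Q_j'f(b)=\sum_a\Pr[\xi_{j-1}=a\mid\xi_j=b]\,D_j(O_j'\mid a,b)f(a), \]
and define $Q_j''$ likewise. In the notation of Lemma~\ref{lem:mix}, $f_j$ is the density of the true law of $(x,O_1',\dots,O_j'',\xi_j)$ with respect to the product law. The hypotheses give $\E\|Q_j'1-1\|_1\le2\delta$ and $\E|\pi_j(f_j)-1|\le2j\delta$, so Lemma~\ref{lem:mix} yields (ii).
\end{proof}

\begin{lemma}\label{lem:split}
Let $y$ be $\delta$-loose with $q$ coordinates, and form a table whose rows are $m$ independent copies of $y$. Let $C_1,\dots,C_q$ be independent, where $C_i$ is a multiset of independent samples from $\nu_i$, of size $m$ if $i$ is short and $m+m_1-1$ if $i$ is long. Then there is a coupling in which, after deleting at most $q(2\delta+\eps)m$ table entries in expectation, column $i$ is contained in $C_i$ for every $i$.
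\end{lemma}

\begin{proof}
Extend column $i$ by $\ell_i-1$ independent samples from $\nu_i$, and regard the extended columns as multisets. Go through the coordinates in the given order and, one row at a time, replace $y_i$ by an independent sample $y_i'$ from $\nu_i$. The later coordinates of this row, together with the extensions, form the disguise $[y_{>i}]$. The pairs $(y_i,[y_{>i}])$ and $(y_i',[y_{>i}])$ are within distance $2\delta$. So the multisets before and after the replacement can be coupled to agree, except that one entry changes with probability at most $2\delta$. Composing these couplings gives independent samples after at most $2q\delta m$ expected changes. Removing the extensions of the short columns costs at most $\eps m$ entries in each.
\end{proof}

\begin{definition}[Scheme]
A \emph{scheme} is a graph $\Pi$ of maximum degree at most $k$ together with a process of the following kind. At each moment we have some disjoint subsets of $V(\Pi)$, called \emph{objects}. Each object carries a random map to $V$, possibly with an auxiliary label, under which every vertex has law $\pi$. There are two kinds of move.
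\begin{enumerate}
\item A \emph{merge} replaces some objects by a single one, consisting of their vertices and some new vertices. The restrictions of its map to the old objects (short, with the old laws as reference laws) and the images of the new vertices (long) must form an $\eps^{1/3}$-loose tuple.
\item A \emph{break} replaces an object by disjoint subsets of it. The restrictions of its map to these subsets (short, with the new laws as reference laws) must form an $\eps^{1/3}$-loose tuple.
\end{enumerate}
Every edge of $\Pi$ must lie in some object whose map always sends it to an edge of $\Gamma$.
\end{definition}

\begin{lemma}\label{lem:scheme}
Claim~\ref{claim:main} holds if there is a scheme with at most $B^2$ vertices and at most $B^2$ moves such that
\begin{enumerate}[(i)]
\item all but $O(t)$ vertices of $\Pi$ have degree $k$;
\item each initial map is injective with probability at least $1-p$;
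\item the initial objects include $B$ identically distributed ones of size $O(1)$, each containing an edge of $\Pi$ whose image has law $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each current object we keep $m$ copies of its map, with all copies for all objects independent. Initially, the copies for the objects in (iii) form $Y$. At a merge, draw for each new vertex $v$ a fresh sample $W_v$ of size $m+m_1-1$ from $\pi$. Then draw the new table from the coupling of Lemma~\ref{lem:split}, given these samples and the copies for the old objects. At a break, use the coupling in the other direction. Both moves preserve independence. The samples $W_v$ are independent of each other and of $Y$, so we may take them from $W$.

Let $C_v$ be the multiset of the $m$ images of $v\in V(\Pi)$ when $v$ first appears. We count errors in expectation. Every later multiset of images of $v$ differs from $C_v$ in $O(B^4\eps^{1/3}m)$ entries, and for a new vertex at most this many entries of $C_v$ are outside $W_v$. If $u$ appears before $v$, then $C_u$ is independent of $W_v$, so $\lesssim pm$ of its entries lie in $W_v$. If $u$ and $v$ appear together, or if $u=v$, then independent entries cause $\lesssim m^2/n\le pm$ coincidences. Two distinct vertices have the same image in one row with probability $\lesssim p$. For initial objects this is (ii). For new vertices it follows from looseness, since a blank list contains a given vertex with probability $\lesssim p$.

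Let $C_v^*$ be the set of vertices of $C_v$ that occur only once in all the multisets $C_u$ together and, if $v$ is new, lie in $W_v$. For each edge $uv$ of $\Pi$, take its $m$ images from an object that maps it to an edge, using the initial objects for the edges in (iii). Keep the images that join $C_u^*$ to $C_v^*$ and meet no other image of $uv$. The union $P$ of these matchings satisfies Claim~\ref{claim:main}(i). The expected number of images not kept is at most $B^{O(1)}(p+\eps^{1/3})m\le m$. If $v$ has degree $k$, then the number of deficient vertices in $C_v^*$ is at most the number of images not kept at $v$. This gives Claim~\ref{claim:main}(ii).
\end{proof}

It remains to construct such a scheme in each of the two cases.

\subsection{Proof of Claim~\ref{claim:main}: the unclustered case}\label{sec:plain}

All objects will be trees. The map of a tree is the tree-indexed Markov chain in which every edge has law $\mu$. Given any one vertex, any other vertex takes each value with probability $\lesssim1/d$.

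For even $k$, a \emph{unit} is a vertex with $s=r$ ports. For odd $k$, it is an edge with $r$ ports at each end, and $s=2r$. Attach a pendant vertex $x_i$, called a \emph{leg}, at each port $i$, and let $\phi_S=\Pr[x_S]/\prod_{i\in S}\pi(x_i)$.

\begin{claim}\label{claim:legs}
Typically $\phi_S\le(\sqrt K\,m_0)^{|S|-1}$ for every set $S$ of at least two legs.
\end{claim}

\begin{proof}
Let $q=|S|$, and let $e_S(x_S)$ be the number of placements of the unit in $\Gamma$ that are compatible with $x_S$. Each value of the map of a tree with $j$ edges has probability $\lesssim1/(nd^j)$.

If $k$ is even, then $\sum e_S^r=T_q\le T\lesssim nd^r$ by Lemma~\ref{lem:count}(i). Hence
\[ \E\,\phi_S^{r-1}\lesssim nd^r(nd^q)^{-r}n^{q(r-1)}=m_0^{(q-1)(r-1)}. \]

Let $k\ge5$ be odd, and let $S$ have $i$ legs at one end and $j$ at the other. Then $\sum e_S^r=\sum c(\bu)^ic(\bv)^j$, where the last sum is over $r$-tuples of ordered edges $u_1v_1,\dots,u_rv_r$. This is a log-convex function of $(i,j)$. It is $\lesssim\kappa^2nd^{2r}\sigma^{i+j-1}$ at five points: trivially at $(1,0)$ and $(0,1)$, by the bound on $T$ at $(r,0)$ and $(0,r)$, and by Lemma~\ref{lem:count}(iii) at $(r,r)$. So the same bound holds for all relevant $(i,j)$, and
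\[ \E\,\phi_S^{r-1}\lesssim\kappa^2nd^{2r}\sigma^{q-1}(nd^{q+1})^{-r}n^{q(r-1)}=\kappa^2m_0^{(q-1)(r-1)}. \]
In both cases Markov's inequality finishes the proof. If $k=3$, then $\phi_S\lesssim m_0\,e(x_1,x_2)$, and we apply Lemma~\ref{lem:count}(iv) with $\gamma=K^{1/4}$.
\end{proof}

The ratios $\phi_S$ do not change when the legs are replaced by trees hanging from them. By Claim~\ref{claim:legs} and Lemma~\ref{lem:free}, these trees followed by the vertices of the unit therefore form an $O(\eps)$-loose tuple. So we may merge $s$ trees through a new unit, and we may break a tree by deleting a unit that has exactly one edge at each port.

We need one more merge. A \emph{spine} of type $i$ is a sequence of $t$ new units whose $i$th port vertices $v_1,\dots,v_t$ lie on a path $v_0v_1\dots v_{t+1}$. Every other port has one leg. The legs, $v_0$ and $v_{t+1}$ all lie in different objects.

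To see that this merge is allowed, let $x$ be the object containing $v_0$ and let $\xi_j=v_{j+1}$. Let $y_j$ consist of the $s-1$ objects attached to the $j$th unit, followed by the vertices of that unit. Both $v_{j-1}$ and $v_{j+1}$ are distributed as its $i$th leg, and $(x,y_1,\dots,y_{j-1})$ is related to $y_j$ only through $v_{j-1}$. So Lemma~\ref{lem:chain} applies with $\delta=O(\eps)$. As each $y_j$ is loose, the object containing $v_{t+1}$, followed by $x,y_1,\dots,y_t$, is an $\eps^{1/3}$-loose tuple.

We now describe the pattern. Let $a=3^s$ and $b_i=3^{i-1}-1$. Take units indexed by the integers. Join port $i$ of unit $j$ to port $i$ of unit $j+a-b_i$, and call this edge an \emph{arc} of type $i$, directed forwards. The resulting graph is $k$-regular, and it is bipartite because $a-b_i$ is odd.

The units $0,\dots,a$ span a forest. Indeed, their arcs join $x$ to $a-y$, where $x,y<a/2$ and $x+y\in\{b_1,\dots,b_s\}$. In a cycle, the largest of the numbers $x,y$, say $x$, would have two neighbours $y<y'\le x$. Then $x+y<x+y'\le2(x+y)$, contradicting $b_{i+1}>2b_i$.

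A \emph{track} is a copy of $a$ consecutive units, which we always index $0,\dots,a-1$; its components are objects. To \emph{advance} a track, add the next unit by a merge and then delete the oldest unit by a break. The initial objects are the components of $2+(2s-1)t$ tracks, and $B$ terminals, each consisting of two units joined by an arc of type $1$. We process the terminals in turn, in two stages.

\emph{Attaching a terminal.} The two units of the terminal lack $2s-1$ incoming arcs. For each missing arc, of type $i$ say, add a spine of type $i$ leading to it. The terminal and the spines form a tree $D$ of units, with arcs directed towards a root. Assign to each unit $w$ of $D$ its own track, advanced once if necessary so that the sides match, and regard $w$ as the next unit of this track. If $w$ has no incoming arc of some type in $D$, then it receives that arc from its track, in the usual way. These arcs supply the legs and the vertex $v_0$ of each spine. They come from different components, so the merges are allowed.

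\emph{Restoring the tracks.} While $D$ has an arc, choose an arc $ww'$, of type $i$ say, such that $w$ has no incoming arc in $D$. Then $w$ has received all its incoming arcs from its own track. Complete this advance, and continue advancing the track until $w$ has index $b_i$. The track is joined to the rest only by the arc $ww'$, so we have a forest throughout and all moves are allowed.

The next unit of this track would take the arc of type $i$ from $w$, which has already gone to $w'$. In the track of $w'$, on the other hand, the unit $w''$ of index $b_i$ has not used its arc of type $i$. Exchange the roles of the two track components containing $w$ and $w''$. This is only a renaming. Now the first track is an ordinary track, and $w'$ receives its arc of type $i$ from its own track. Remove $w$ from $D$. When only the root is left, complete the advance of its track.

Each terminal takes $O(t)$ moves and leaves ordinary tracks behind. Every vertex of the resulting graph $\Pi$ has degree $k$, except in the initial and final tracks. So Lemma~\ref{lem:scheme} applies.

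\subsection{Proof of Claim~\ref{claim:main}: the clustered case}\label{sec:clustered}

Now $k=2r+1$ with $r\ge2$, and $T\gtrsim\kappa nd^r\sigma^{r-1}$. By \eqref{eq:convex},
\[ \beta:=T/T_{r-1}\ge\kappa^{1/r}\sigma. \]
Claim~\ref{claim:legs} may fail here, so we build with copies of $K_{r,r}$ instead of units.

A \emph{block} is a pair $(\bu,\bx)$ of $r$-tuples, from $V^+$ and $V^-$ respectively, that are completely joined. Choose a block uniformly. Then choose \emph{tips} $u^*\in N(\bx)$ and $x^*\in N(\bu)$ uniformly and independently. Let $\PP$ be the law of this \emph{tipped block}. All its vertices have law $\pi$, and $u_1x_1$ has law $\mu$.

\begin{claim}\label{claim:flex}
Typically $c(\bu),c(\bx)\ge\eps\beta$. Moreover, typically each of $u_i$ and $x_i$ has conditional probability at most $\eps^{20}$ given the tipped block without the pair $u_i,x_i$.
\end{claim}

\begin{proof}
The tuples with $c(\bu)<\eps\beta$ contribute at most $\eps\beta T_{r-1}=\eps T$ to $T$. This proves the first assertion, and so a tipped block typically has probability at most $2/(T\eps^2\beta^2)$.

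Deleting $u_i$ and $x_i$ leaves a homomorphism of $K_{r,r}$ minus an edge. By H\"older's inequality, with $\bz$ ranging over $(r-1)$-tuples, the number of these is
\[ \sum_{\bz,u}c(\bz)c(\bz,u)^{r-1}\le\Big(\sum_{\bz,u}c(\bz,u)^r\Big)^{\frac{r-2}{r-1}}\Big(\sum_{\bz,u}c(\bz)^{r-1}c(\bz,u)\Big)^{\frac1{r-1}}\le T\Big(\frac d\beta\Big)^{\frac1{r-1}}\le T\sigma^2. \]
So by \eqref{eq:point}, the pair $(u_i,x_i)$ typically has conditional probability at most $2\sigma^2/(\eps^3\beta^2)$ given the rest.

Each value of $(\bu,\bx,u^*)$ has probability $2/(Tc(\bx))$. By Lemma~\ref{lem:count}(ii), the tuple $(\bu,u^*)$ is therefore typically not heavy. Then $x_i$ has fewer than $L^{20}$ possible values given all the other vertices, so its actual value typically has conditional probability at least $\eps/L^{20}$. Hence $u_i$ alone typically has conditional probability at most $2L^{20}\sigma^2/(\eps^4\beta^2)\le\eps^{20}$. The case of $x_i$ is symmetric.
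\end{proof}

To \emph{renew} a tipped block is to resample the pairs $(u_1,x_1),\dots,(u_r,x_r)$ in turn, each conditionally on everything else. In the pattern, each resampled pair consists of two new vertices. Suppose that a block is repeatedly given new tips and renewed, and that each tip has one further edge. Then all degrees equal $k$. Indeed, a block vertex starts with $r+1$ neighbours, and later meets $r-1$ block vertices and one new tip. A tip starts with $r$ neighbours, meets $r$ more, and has its further edge.

To return a block to its starting point we need rapid mixing. Consider the $r+1$ partitions that correspond to resampling the tips and then the $r$ pairs. Apply Lemma~\ref{lem:exp} repeatedly to remove \emph{pieces} from the space of tipped blocks, until the remainder has measure less than $\eps$. Treat the remainder as one last piece. The \emph{label} of a tipped block is its piece. In all pieces but the last, conditioning on the label increases conditional probabilities on a line by a factor $O(1/\eps)$.

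Let $X_0,\dots,X_t$ be the blocks obtained from a $\PP$-random tipped block by $t$ sweeps within its piece. Given the label, this is a stationary Markov chain, and consecutive terms have correlation at most $1-\lambda$ unless the piece is the last. A \emph{terminal} is a label together with two conditionally independent blocks from its piece. By Claim~\ref{claim:flex}, the vertices of a terminal are typically distinct.

We supply the further edges as follows. In the $j$th sweep, the block $X_{j-1}$ with its new tips has law $\PP$. Call it $b_2$, and extend it to a Markov chain $b_0,\dots,b_4$ of tipped blocks of law $\PP$, in which the tip $x^*$ of $b_i$ and the tip $u^*$ of $b_{i+1}$ form an edge of law $\mu$. We call these four edges \emph{links}, and we discard the two outer tips. Renew $b_1$ and $b_3$ according to $\PP$, obtaining $b_1'$ and $b_3'$. The renewal of $b_2$ within its piece is $b_2'=X_j$. Renewals preserve $\PP$ and the tips, so the chain has the same law whichever version of each block is used.

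From now on $b_i$ denotes a block without its tips. A \emph{front} is a pair of consecutive blocks together with the link between them. The \emph{inputs} of the sweep are the front $(b_0,b_1)$ and the blocks $b_3,b_4$. Its \emph{outputs} are the blocks $b_0,b_1'$ and the front $(b_3',b_4)$. Thus a front and two blocks go in, and a front and two blocks with the same laws come out.

Let $y_j'$ be the tuple of outputs, all short. Let $y_j$ consist of the inputs, which are short, followed by these long coordinates: the ends of the last three links, the vertices of $b_1'$ and $b_3'$, and, if $j\ge2$, the vertices of $X_{j-1}$.

\begin{claim}\label{claim:step}
The tuples $y_j$ and $y_j'$ are $O(\eps)$-loose. Together with the label, each of $X_j$ and $(X_0,y_1,\dots,y_{j-1})$ is $O(\eps)$-free of $y_j$, also for lists of half the length. The same holds with the tuples $y'$ in place of the tuples $y$.
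\end{claim}

\begin{proof}
We check (F1) and (F2). The two tips of a block are independent given the block, so $b_0,\dots,b_4$ is a Markov chain. The density $\phi$ of consecutive blocks $(\bu,\bx)$ and $(\bu',\bx')$ with respect to two independent blocks is the average of $\psi$ over $N(\bx')\times N(\bu)$. Hence $\phi\lesssim(n/d)\,e(\bx',\bu)/(c(\bu)c(\bx'))$. The tuple $\bu$ has probability $2c(\bu)^r/T$. So for independent blocks, Lemma~\ref{lem:count}(iii) gives
\[ \E\,\phi^r\lesssim(n/d)^rZ/T^2\lesssim n^{r-1}d^{-r}\sigma=m_0^{r-1}. \]
By convexity, the same bound holds for any two blocks of the chain. Therefore the joint density of any $q$ of the blocks is typically at most $(K^{1/3}m_0)^{q-1}$. A front depends on the other blocks only through its block nearest to them. Revealing the label in addition to a version of $b_2$ typically costs a factor $O(1/\eps)$. This proves (F1) for the inputs and for the outputs, given one of them, and also given the label and either $X_{j-1}$ or $X_j$.

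For (F2), each of the following has typically conditional probability at most $\eps^{10}$, where the label may be revealed along with a version of $b_2$.
\begin{enumerate}
\item A vertex, given everything on the other side of a link. Here the bound $\lesssim1/d$ follows from $\psi\lesssim n/d$.
\item A tip, given a version of its block and the other tip. This is the first part of Claim~\ref{claim:flex}.
\item A vertex of one version of a block, given the other version and the tips. This follows from the second part of Claim~\ref{claim:flex} and \eqref{eq:point}, since each resampling step is reversible.
\item A vertex of a tipped block, given any one other vertex of it. For two tips this follows from the second item. Any other two vertices lie in a common uniformly random block, so we can use the first part of Claim~\ref{claim:flex} and \eqref{eq:point}.
\end{enumerate}
By \eqref{eq:point} we may drop part of the conditioning at the cost of a factor $1/\eps$. The four items thus give (F2) for looseness, and (F2) given $X_j$ and the label.

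Finally, condition on the label and on $(X_0,y_1,\dots,y_{j-1})$. If we also reveal $X_{j-1}$, then the earlier variables become irrelevant, and we have (F1) and (F2) for all coordinates except the vertices of $X_{j-1}$. By \eqref{eq:point} these bounds survive when $X_{j-1}$ is hidden again. For $j\ge2$, the vertices of $X_{j-1}$ satisfy (F2) by the third item, because its renewal depends on the revealed variables only through $X_{j-2}$, its tips and the label. The argument for $y'$ is the same, without long coordinates.
\end{proof}

Apply Lemma~\ref{lem:chain} conditionally on the label, with $x=X_0$ and $\xi_j=X_j$, keeping the unconditional reference laws for the coordinates of $y_j$. By Claim~\ref{claim:step} we may take $\delta$ to have mean $O(t\eps)$ over the labels, and the last piece has probability less than $\eps$. It follows that the triple consisting of the label, $X_0$ and $X_t$, with the terminal as its reference law, followed by $y_1,\dots,y_t$, is $\eps^{1/3}$-loose. The same holds for $y_1',\dots,y_t'$.

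So we may merge a terminal, $t$ fronts and $2t$ blocks into one object that contains all $t$ sweeps. We may then break this object into the terminal, $t$ fronts and $2t$ blocks. The terminal law is symmetric, so we can repeat these two moves with the two blocks of the terminal interchanged. The $2t$ sweeps through these two blocks then form a closed cycle.

Start with $B$ terminals, $t$ fronts and $2t$ blocks, and treat each terminal in this way. Every tip gets exactly one link and is present during exactly one renewal of its block: in a front, the first block has had this renewal, and the second gets it when the front is next used. By the degree count above, every vertex of the resulting graph $\Pi$ has degree $k$, except in the initial and final fronts and blocks. The scheme has $O(Bt)$ vertices and $4B$ moves, and its initial maps are typically injective. So Lemma~\ref{lem:scheme} applies. This completes the proof of Claim~\ref{claim:main}, and with it the proof of Theorem~\ref{thm:main}. \qed

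\end{document}
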